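\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

\title{Existence of everted states in finite elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that thin spherical caps and thin tubes of finite length have everted equilibria in three-dimensional compressible isotropic elasticity. These are injective classical solutions, their traction vanishes at every boundary point, and they are local but not global minimizers of the energy. They come from a general result: every isolated set of local minimizers of the bending energy of a surface is approximated by $C^{1,\alpha}$ local minimizers of finite elasticity, with no convexity assumption on the energy density.
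\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be the natural configuration of a hyperelastic body with strain energy density $W$. If no loads are applied, the energy of a deformation $y:\Omega\to\R^3$ is $\int_\Omega W(\nabla y)$, and the equilibrium equations are
\begin{equation}\label{free}
\dv DW(\nabla y)=0\ \text{ in }\Omega,\qquad DW(\nabla y)\,m=0\ \text{ on }\partial\Omega,
\end{equation}
where $m$ is the outer normal. Rigid motions solve \eqref{free}. Experience suggests that there are other solutions, since a piece of rubber hose or half a tennis ball stays at rest after being turned inside out. The \emph{eversion problem} asks for a proof that such solutions exist. It goes back to Armanni and Almansi \cite{Ar,Al}, it is among the challenges that Truesdell addressed to analysts \cite{T}, and it is the usual illustration of nonuniqueness in traction problems \cite{B,C}.

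The classical constructions \cite{R,Er,An,Sz,HO} assume spherical or cylindrical shape. For a cap or a finite tube they leave, in general, a nonzero traction on the rim. To our knowledge there is no existence theorem for \eqref{free} in these two cases for a general class of materials.

A variational proof meets two obstacles, both in Ball's list of open problems \cite{B}. First, an everted state is not a global minimizer, and Problem 9 in that list asks for general methods producing local minimizers that are not global. Second, when $W$ blows up as $\det\nabla y\to0$, the direct method gives neither regularity nor the weak form of \eqref{free} (Problems 3 and 5).

Our starting point is the method of Mainini, Ognibene and Percivale \cite{MOP} for the pure traction problem. They add constraints that exclude the global minimizers, minimize the rescaled energy in a closed ball, and use geometric rigidity and the limit problem to show that the minimizer lies inside the ball. In \cite{MOP} the small parameter is the size of the load and the ball is centered at a rotation. Here the small parameter is the thickness $h$ of a shell, and the ball is centered at the mirror image of its midsurface. The principle of transferring local minimality from a limit problem is due to Kohn and Sternberg \cite{KS}; see also the discussion of Problem 9 in \cite{B}.

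The main new step is to show that the constrained minimizer is a classical solution. Its energy is of order $h^3$, which is the volume of a single cube of side $h$, so the energy bound alone does not make the strain small on such cubes. However, convergence of the minimal values rules out concentration, and every such cube carries energy $o(h^3)$. We prove a regularity theorem at this scale, valid up to the faces and the edges of the shell. It gives uniformly small strain, although the rotations are large. This allows us to work with a quasiconvex lower bound for $W$ and to return to $W$ at the end. The absence of concentration also yields injectivity.

\subsection*{Plan of the paper}
Section \ref{main} contains the assumptions and the statements. In Section \ref{classical} we compare them with earlier work and recall two known theorems. The proofs are in Section \ref{proofs}. In Section \ref{example} we construct bodies homeomorphic to a ball with arbitrarily many stable unloaded configurations.

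\section{Main results}\label{main}

We write $d(F):=\dist(F,SO(3))$. A rigid motion is a map $x\mapsto Rx+a$ with $R\in SO(3)$ and $a\in\R^3$. The letters $c,C$ denote positive constants, independent of the thickness, that may change from line to line.

\subsection*{Assumptions on the elastic energy density}
Throughout, $W:\R^{3\times3}\to[0,+\infty]$ is a Borel function such that
\begin{gather}
W(RFQ)=W(F)\quad\text{for all }R,Q\in SO(3)\text{ and all }F,\tag{W1}\label{W1}\\
W(I)=0,\text{ and $W$ is $C^3$ in an open neighborhood $\mathcal U$ of }SO(3),\tag{W2}\label{W2}\\
W(F)\ge c\,d(F)^2\quad\text{for all }F.\tag{W3}\label{W3}
\end{gather}
Then $DW(I)=0$, and $\CC:=D^2W(I)$ is given by $\CC G=2\mu\sym G+\lambda(\tr G)I$ with $\mu>0$ and $3\lambda+2\mu>0$. We set
\[
\nu:=\frac{\lambda}{2(\lambda+\mu)}\in\Big(-1,\frac12\Big),\qquad \mathsf D:=\frac{\mu}{6(1-\nu)}.
\]

\subsection*{Model energy densities}
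No convexity and no upper bound are required, so we may have $W(F)=+\infty$ for $\det F\le0$. With this convention the assumptions hold for the neo-Hookean density
\[
\tfrac\mu2(|F|^2-3)-\mu\log\det F+\tfrac\lambda2(\log\det F)^2,\qquad\lambda\ge0,
\]
and for the Saint Venant--Kirchhoff density, which is not quasiconvex. To check \eqref{W3}, apply $s^2-1-2\log s\ge(s-1)^2$ and $(s^2-1)^2\ge(s-1)^2$ to the singular values of $F$.

\subsection*{Energy functionals}
Let $S$ be the interior of a smooth, compact, connected, oriented surface embedded in $\R^3$, with smooth and possibly empty boundary. Let $n$ be its unit normal and $\Pi=\nabla n$ its shape operator. For small $h>0$ the body is
\[
S^h:=\{x+tn(x):x\in S,\ |t|<h/2\},\qquad \pi(x+tn(x)):=x.
\]
Its lateral face meets the other two faces at right angles. Given $f\in L^\infty(S,\R^3)$ with $\int_Sf=0$, we define on $H^1(S^h,\R^3)$
\[
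\G_h(y):=\int_{S^h}W(\nabla y)-h^3\int_Sf\cdot\bar y,\qquad \bar y(x):=\frac1h\int_{-h/2}^{h/2}y(x+tn(x))\,dt.
\]
The load term is the work of the body force $f_h(x+tn):=h^2f(x)/\det(I+t\Pi(x))$. In the eversion problem $f=0$.

Let $\I$ be the set of isometric immersions $u\in H^2(S,\R^3)$. For $u\in\I$, let $R_u(x)\in SO(3)$ be the rotation with $R_u\tau=\partial_\tau u$ for all $\tau\in T_xS$. Put $n_u:=R_un$ and $\Pi_u\tau:=R_u^T\partial_\tau n_u$. The bending energy and the limit functional are
\[
\B(u):=\frac{\mathsf D}2\int_S(1-\nu)|\Pi_u-\Pi|^2+\nu\big(\tr(\Pi_u-\Pi)\big)^2,\qquad \F_0(u):=\B(u)-\int_Sf\cdot u.
\]
The Gauss equations hold a.e.\ for $u\in\I$, see \cite[Section 2]{HV}. That is, $\det\Pi_u$ is the Gauss curvature of $S$, and the covariant Hessian of $u$ is $-(\Pi_u\tau\cdot\tau')n_u$. Hence $R_u^T\partial_\tau R_u=a\otimes n-n\otimes a$ with $a=(\Pi_u-\Pi)\tau$. We use two consequences.
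\begin{itemize}
\item[(I1)] If $\B(u_j)$ is bounded then, up to translations and subsequences, $u_j\rightharpoonup u\in\I$ in $H^2$. Moreover $\Pi_{u_j}\rightharpoonup\Pi_u$ in $L^2$ and $\B(u)\le\liminf\B(u_j)$.
\item[(I2)] If $\Pi_u=\Pi_v$, then $R_uR_v^T$ is constant, so $u$ and $v$ differ by a rigid motion.
\end{itemize}
The \emph{mirror image} of $S$ is the isometry $u_*(x):=-x$. It satisfies $n_{u_*}=n$ and $\Pi_{u_*}=-\Pi$.

We also use the rigidity estimate of \cite{FJM,FJM2}. If $U\subset\R^3$ is a bounded Lipschitz domain and $v\in H^1(U,\R^3)$, there is $R\in SO(3)$ with
\begin{equation}\label{rigidity}
\int_U|\nabla v-R|^2\le C_U\int_Ud(\nabla v)^2.
\end{equation}
The constant is invariant under similarities, and it is uniform over domains that are uniformly bi-Lipschitz equivalent.

\subsection*{Main results}

\begin{definition}[\bf stable equilibrium]\label{stable}
A map $y$ is a \emph{stable equilibrium} of $S^h$ if:
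\begin{itemize}
\item[(a)] $y\in C^{1,\alpha}(\overline{S^h},\R^3)$ for some $\alpha>0$, with $\nabla y\in\mathcal U$ and $\det\nabla y>0$ on $\overline{S^h}$;
\item[(b)] $-\dv DW(\nabla y)=f_h$ in distributions, and $DW(\nabla y)m=0$ at every point of each closed face of $S^h$;
\item[(c)] $\G_h(y)\le\G_h(z)$ for all $z\in H^1(S^h,\R^3)$ in an $L^2$-neighborhood of $y$.
\end{itemize}
\end{definition}

Our first result solves the eversion problem for thin bodies.

\begin{theorem}\label{eversion}
Let $f=0$. Let $S$ be either a smooth connected domain of the unit sphere, such as a cap of any opening angle, or the cylinder $\mathbb S^1\times(0,L)$ with any $L>0$. For every small enough $h$, the body $S^h$ has a stable equilibrium $y_h$ that belongs to $C^2(S^h,\R^3)$ and is injective on $\overline{S^h}$. As $h\to0$,
\begin{equation}\label{insideout}
\sup_{S^h}|y_h-u_*\circ\pi|\to0,\qquad\fint_{S^h}|\nabla y_h-R_{u_*}\circ\pi|^2\to0,
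\end{equation}
and $h^{-3}\G_h(y_h)$ tends to $4\mathsf D(1+\nu)|S|$ in the spherical case and to $2\mathsf D|S|$ in the cylindrical case.
\end{theorem}

Property \eqref{insideout} says that the body is inside out. The normal fiber at $x$ pointed away from the center, or from the axis. It is now attached at $-x$ with the same direction, so it points inward.

Theorem \ref{eversion} rests on a result for arbitrary shells. Distances between maps on $S$ are taken in $L^2(S,\R^3)$.

\begin{definition}[\bf isolated set]
A nonempty, translation invariant set $\A\subset\I$ is \emph{isolated with radius $\delta>0$} if it is exactly the set of minimizers of $\F_0$ in $\{u\in\I:\dist(u,\A)\le\delta\}$. We write $\F_0(\A)$ for the minimal value.
\end{definition}

\begin{theorem}\label{general}
Let $\A$ be isolated with radius $\delta$. There is $h_0>0$ such that for $h<h_0$ the problem
\begin{equation}\label{problem}
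\min\big\{\G_h(y):\ y\in H^1(S^h,\R^3),\ \dist(\bar y,\A)\le\delta\big\}
\end{equation}
has a solution, and the following holds for any choice of solutions $y_h$.
\begin{itemize}
\item[(i)] $y_h$ is a stable equilibrium. If $f=0$, then $y_h\in C^2(S^h,\R^3)$.
\item[(ii)] $h^{-3}\G_h(y_h)\to\F_0(\A)$ and $\sup_{S^h}d(\nabla y_h)\to0$ as $h\to0$. Every vanishing sequence of thicknesses has a subsequence along which, after translations and for some $u\in\A$,
\[
\sup_{S^h}|y_h-u\circ\pi|\to0,\qquad\fint_{S^h}|\nabla y_h-R_u\circ\pi|^2\to0.
\]
\item[(iii)] If every $u\in\A$ is injective on $\overline S$, then $y_h$ is injective on $\overline{S^h}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{elliptic}
Let $f=0$, and suppose that the Gauss curvature of $S$ is positive at some point. For every small enough $h$, the body $S^h$ has a stable equilibrium with positive energy.
\end{corollary}

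\begin{corollary}\label{global}
For every $S$ and $f$ as above and every small enough $h$, the functional $\G_h$ attains its minimum on $H^1(S^h,\R^3)$, and all its minimizers are stable equilibria.
\end{corollary}

\begin{remark}\rm
The threshold $h_0$ is not explicit. Some restriction on the thickness is expected, since thick shallow caps snap back in experiments and simulations \cite{TJHV}. We do not claim that everted states are unique or axisymmetric, and we do not treat incompressible materials.
\end{remark}

\section{The classical approaches via symmetry and dimension reduction}\label{classical}

The semi-inverse method looks for an everted tube of the form
\[
(r,\vartheta,z)\mapsto(\varrho(r),\vartheta,-\ell z),\qquad\varrho'<0,\quad\ell>0,
\]
and uses a similar ansatz for spheres. The equilibrium equations become an ordinary differential equation. Rivlin \cite{R} and Ericksen \cite{Er} treated incompressible materials. Further existence results and computations are due to Antman \cite{An}, Szeri \cite{Sz}, and Haughton and Orr \cite{HO}. This method covers thick bodies, and it is exact for a complete sphere, which has no rim. For a tube, the single constant $\ell$ is used to cancel the resultant force on the ends. Cancelling the traction pointwise is a restriction on the material, studied by Chen and Haughton \cite{CH}. Theorem \ref{eversion} gives pointwise boundary conditions for every material satisfying \eqref{W1}--\eqref{W3}, together with minimality under nonsymmetric perturbations.

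Local minimizers that are not global have been obtained from homotopy classes under displacement boundary conditions \cite{PS}, and from incompatible energy wells \cite{BJ}. Neither mechanism applies to a free cap with a single well. Besides \cite{MOP}, the closest work is by Cicalese, Ruf and Solombrino \cite{CRS}. They approximate isolated local minimizers of a prestrained rod model by three-dimensional local minimizers in the energy space. For shells, Theorem \ref{general} also gives regularity, the equilibrium equations and injectivity. Regular minimizers were known for small Dirichlet data, through the implicit function theorem \cite{Z,NS}. Those deformations stay close to one rigid motion, which need not be the case in Corollary \ref{global}.

From dimension reduction we need the compactness theorem and lower bound of Friesecke, James, Mora and M\"uller. See also \cite[Section 3]{LP} for general surfaces with Lipschitz boundary.

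\begin{theorem}[\cite{FJMM}]\label{FJMM}
Let $V$ be continuous and satisfy \eqref{W1}--\eqref{W3}, with $D^2V(I)=\CC$. Let $h_j\to0$ and $\int_{S^{h_j}}V(\nabla y_j)\le Ch_j^3$. Up to translations and subsequences, the maps $(x,t)\mapsto y_j(x+h_jtn(x))$ converge in $H^1(S\times(-\frac12,\frac12))$ to some $u\in\I$, independent of $t$, and
\[
\B(u)\le\liminf_{j\to\infty}h_j^{-3}\int_{S^{h_j}}V(\nabla y_j).
\]
The same holds if $\partial S$ is only Lipschitz.
\end{theorem}

We also need a theorem of Hornung and Vel\v ci\'c, which builds on work of \v Sver\'ak.

\begin{theorem}[{\cite[Theorem 2.1]{HV}}]\label{HV}
Every $u\in\I$ is $C^\infty$ on the open subset of $S$ where the Gauss curvature is positive.
\end{theorem}

\section{Proof of the main results}\label{proofs}

A \emph{wedge} is $\R^3$, an open half-space, or the intersection of two open half-spaces with orthogonal normals. We recall from \cite[Proposition 2.32]{D} that a quasiconvex function $g$ with $|g(F)|\le M(1+|F|^2)$ satisfies
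\begin{equation}\label{lip}
|g(F)-g(G)|\le CM(1+|F|+|G|)|F-G|.
\end{equation}

We first replace $W$ by a better behaved density. Lower bounds that match $W$ near $SO(3)$ were used in \cite{FT,CDKM,NS}. The following variant has quadratic growth and is coercive at a free boundary.

\begin{lemma}\label{V}
There are $\eps_0>0$ and a quasiconvex function $V$ satisfying \eqref{W1} such that
\[
c\,d^2\le V\le\min\{W,Cd^2\},\qquad V=W\ \text{ on }\{d\le\eps_0\}.
\]
Moreover, if $d(F)\le\eps_0$, $K$ is a wedge and $\varphi\in H^1(K,\R^3)$ has bounded support, then
\begin{equation}\label{coercive}
\int_K\big(V(F+\nabla\varphi)-W(F)-DW(F):\nabla\varphi\big)\ge c\int_K|\nabla\varphi|^2.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $U\ge c\,d^2$ be a Borel function that equals $W$ on a set $\{d\le2a\}\subset\mathcal U$, $a>0$. We show that \eqref{coercive} holds for $U$ when $d(F)$ is small.

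Choose $R\in SO(3)$ with $\eps:=|F-R|=d(F)\le a$. We claim that
\begin{equation}\label{pointwise}
U(F+G)-W(F)-DW(F):G\ge c\,d(R+G)^2-C\eps|G|^2\quad\text{for all }G.
\end{equation}
If $|G|\le a$, the left side is $\int_0^1(1-s)D^2W(F+sG)[G,G]\,ds$, which differs from $W(R+G)$ by at most $C\eps|G|^2$. If $|G|>a$, we use $U(F+G)\ge\frac c2d(R+G)^2-c\eps^2$ and $W(F)+|DW(F)|\le C\eps$. This proves \eqref{pointwise}.

Choose the origin so that $K$ is a cone, and let $\varphi$ vanish outside $B_{\rho/2}$. By \eqref{rigidity} there is $R'\in SO(3)$ with
\[
\int_{K\cap B_\rho}|R+\nabla\varphi-R'|^2\le C\int_Kd(R+\nabla\varphi)^2.
\]
On $7/8$ of the domain the integrand on the left equals $|R-R'|^2$. Hence $\int_K|\nabla\varphi|^2\le C\int_Kd(R+\nabla\varphi)^2$. Integrating \eqref{pointwise} gives the assertion for small $\eps$.

\textbf{Step 2.} Let $W_1:=\min\{W,\Lambda d^2\}$, with $\Lambda$ so large that $W_1=W$ near $SO(3)$. Let $V$ be the quasiconvex envelope of $W_1$. It inherits \eqref{W1}, and by \cite[Theorem 6.9]{D}
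\[
V(F)=\inf\Big\{\int_{(0,1)^3}W_1(F+\nabla\varphi):\varphi\in W_0^{1,\infty}((0,1)^3,\R^3)\Big\}.
\]
By \eqref{rigidity} and Jensen's inequality, $V\ge c\,d^2$. Step 1 with $U=W_1$ and $K=\R^3$ shows that $V=W$ near $SO(3)$. Step 1 with $U=V$ then gives \eqref{coercive}.
\end{proof}

\begin{lemma}\label{projection}
Let $d(F)$ be small enough and let $\mathcal N\subset\R^3$ be an orthonormal set. There is $F'\in\mathcal U$ with $DW(F')m=0$ for all $m\in\mathcal N$ and $|F'-F|\le C\sum_{m\in\mathcal N}|DW(F)m|$.
\end{lemma}

\begin{proof}
Let $F=RU$ be the polar decomposition. By frame indifference $DW(F)=F\,\Sigma(U)$, where $\Sigma(U):=U^{-1}DW(U)$ is symmetric. Since $\Sigma(I)=0$ and $D\Sigma(I)=\CC$, the map $\Sigma$ is a local diffeomorphism of the symmetric matrices near $I$. Let $P$ be the orthogonal projection onto $\mathcal N^\perp$. Define $U'$ by $\Sigma(U')=P\Sigma(U)P$ and set $F':=RU'$. By symmetry, $|\Sigma(U)-P\Sigma(U)P|\le2\sum_m|\Sigma(U)m|$, and the estimate follows.
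\end{proof}

The next lemma belongs to the classical theory of linear elasticity near edges. We reduce it to the following fact \cite[Theorem 2]{BR}. On a square $Q$, the solution operator of $\Delta^2\phi=g$, $\phi\in H^2_0(Q)$, is bounded from $H^{-1}$ to $H^3$ and from $L^2$ to $H^4$. By interpolation,
\begin{equation}\label{biharmonic}
\phi\in H_0^2(Q),\quad\Delta^2\phi=\dv G\quad\Longrightarrow\quad\|\phi\|_{H^{3+s}}\le C\|G\|_{H^s}\qquad(0\le s\le1).
\end{equation}

\begin{lemma}\label{linear}
Let $K$ be a wedge, $z\in\overline K$ and $D_\rho:=K\cap B_\rho(z)$. Suppose that $w\in H^1(D_{3/4},\R^3)$ satisfies $\int_{D_{3/4}}\CC\nabla w:\nabla\psi=0$ for all $\psi\in C_c^\infty(B_{3/4}(z),\R^3)$. Then
\[
\|\nabla w\|_{C^{0,1/4}(\overline{D_{1/2}})}\le C\|\nabla w\|_{L^2(D_{3/4})},\qquad C=C(\lambda,\mu).
\]
In particular $(\CC\nabla w)m=0$ pointwise on each closed face of $K$ within $B_{1/2}(z)$.
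\end{lemma}

\begin{proof}
In the interior and near a flat face the estimate is standard, by Korn's inequality and difference quotients. By a covering argument it suffices to work near the origin, with $K=\omega\times\R$ and $\omega=(0,\infty)^2$. We subtract from $w$ its mean. The statements below hold on squares $Q=(0,a)^2$, where $a$ is reduced finitely many times. They come with bounds by $C\|\nabla w\|_{L^2}$, uniform for $|x_3|\le a$. Greek indices range over $\{1,2\}$, and a prime denotes the upper left $2\times2$ block of a matrix.

Difference quotients in $x_3$ and Korn's inequality show that each $\partial_3^kw$ is locally an $H^1$ solution of the same problem. Thus $x_3\mapsto w(\cdot,x_3)$ is smooth with values in $H^1(Q)$. Fix $x_3$ and $s\in\{0,\frac14\}$. We claim that on this cross section
\begin{equation}\label{gain}
w,\ \partial_3w,\ \partial_3^2w\in H^{1+s}\quad\Longrightarrow\quad w\in H^{2+s}.
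\end{equation}
Apply \eqref{gain} to the derivatives $\partial_3^kw$, first with $s=0$ and then with $s=\frac14$. We obtain that $\nabla w$ and $\partial_3\nabla w$ are bounded in $H^{5/4}(Q)\subset C^{0,1/4}(\overline Q)$, which proves the lemma. It remains to prove \eqref{gain}.

\textbf{Step 1 (stress functions).} Let $e:=\sym\nabla w$ and $\sigma:=\CC e$, and extend $\sigma$ by zero outside $\omega$. The weak formulation gives $\sum_\beta\partial_\beta\sigma_{i\beta}=g_i$ in $(-a,a)^2$, where $g_i:=-\partial_3\sigma_{i3}$. Extension by zero preserves $H^s$, because $s<\frac12$. So, after a cutoff, $g\in H^s(\R^2)$ has compact support in $\overline\omega$.

Choose smooth functions $k_1,k_2,k_3$ on $\mathbb S^1$, supported in $\omega$, with $\int_{\mathbb S^1}k_\gamma(\xi)\xi_\beta\,d\xi=\delta_{\gamma\beta}$ and $\int_{\mathbb S^1}k_3=1$. Consider the radial stress fields of Flamant type
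\[
T_\gamma(x):=k_\gamma\Big(\frac x{|x|}\Big)\frac{x\otimes x}{|x|^3},\qquad T_3(x):=k_3\Big(\frac x{|x|}\Big)\frac x{|x|^2}.
\]
Integration in polar coordinates gives $(\dv T_\gamma)_\beta=\delta_{\gamma\beta}\delta_0$ and $\dv T_3=\delta_0$. These kernels are smooth away from $0$ and homogeneous of degree $-1$. After a cutoff at infinity, their Fourier transforms are therefore $O((1+|\xi|)^{-1})$. Hence
\[
\tau:=T_1*g_1+T_2*g_2\quad\text{and}\quad\tilde\tau:=T_3*g_3
\]
belong to $H^{1+s}_{\rm loc}(\R^2)$. They are supported in $\overline\omega+\overline\omega=\overline\omega$.

The symmetric field $\sigma'-\tau$ and the vector field $(\sigma_{31},\sigma_{32})-\tilde\tau$ are divergence free in $(-a,a)^2$ and vanish outside $\overline\omega$. So there are $\phi\in H^2$ and $\chi\in H^1$ with
\[
\sigma'-\tau=\operatorname{cof}\nabla^2\phi,\qquad(\sigma_{31},\sigma_{32})-\tilde\tau=(-\partial_2\chi,\partial_1\chi).
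\]
Since $(-a,a)^2\setminus\overline\omega$ is connected, we may take $\phi=\chi=0$ there.

\textbf{Step 2 (compatibility).} In $Q$ we have
\[
\Delta\chi=\mu\,\partial_3(\partial_1w_2-\partial_2w_1)-\operatorname{curl}\tilde\tau\in H^s.
\]
Odd reflection across both axes gives $\chi\in H^{2+s}$. Next,
\[
2\mu e'=\sigma'-\nu(\tr\sigma'+2\mu\,\partial_3w_3)I,\qquad\partial_2^2e_{11}+\partial_1^2e_{22}-2\partial_1\partial_2e_{12}=0.
\]
It follows that, in $Q$, $(1-\nu)\Delta^2\phi$ is a combination of second derivatives of $\tau$ and $\partial_3w_3$. Thus it is the divergence of an $H^s$ field.

Let $\zeta$ be a cutoff near the corner. Then $\zeta\phi\in H_0^2(Q)$, and $\Delta^2(\zeta\phi)-\zeta\Delta^2\phi$ involves at most three derivatives of $\phi$. So $\Delta^2(\zeta\phi)\in H^{-1}$, and $\phi\in H^3$ near the corner. For a smaller cutoff the commutator is in $L^2$, and \eqref{biharmonic} gives $\phi\in H^{3+s}$.

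Therefore $\sigma_{i\beta}\in H^{1+s}$. Since $e_{33}=\partial_3w_3\in H^{1+s}$, we get $e\in H^{1+s}$. Now \eqref{gain} follows from
\[
\partial_\alpha\partial_\beta w_\gamma=\partial_\alpha e_{\beta\gamma}+\partial_\beta e_{\alpha\gamma}-\partial_\gamma e_{\alpha\beta},\qquad\partial_\beta w_3=2e_{\beta3}-\partial_3w_\beta.\qedhere
\]
\end{proof}

We turn to the nonlinear estimate. Let $K$ be a wedge with $0\in\overline K$, and put $K_r:=K\cap B_r(0)$. We call $v$ an \emph{$\eta$-minimizer on $K_r$} if
\[
\int_{K_r}V(\nabla v)\le\int_{K_r}V(\nabla v+\nabla\varphi)+\eta\int_{K_r}\big(1+|\nabla v|^2+|\nabla\varphi|^2\big)
\]
for all $\varphi\in H^1(K_r,\R^3)$ vanishing near $\partial B_r$. We call $F\in\mathcal U$ \emph{free in $B_r$} if $DW(F)m=0$ for the normal $m$ of each bounding plane of $K$ that meets $B_r$. The next proof follows the blow-up method of Evans \cite{E}; see \cite{AF} for its use under local assumptions on the integrand. Comparing only with free matrices is what makes it work at an edge.

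\begin{lemma}\label{decay}
There are $\theta\in(0,\frac1{64}]$ and $\eps_1>0$ with the following property. Let $v$ be an $\eta$-minimizer on $K_r$, let $F$ be free in $B_r$, and assume
\[
d(F)\le\eps_1,\qquad E:=\fint_{K_r}|\nabla v-F|^2+\sqrt\eta\le\eps_1^2.
\]
Then there is $F'$, free in $B_{\theta r}$, with $\fint_{K_{\theta r}}|\nabla v-F'|^2\le E/8$ and $|F'-F|\le C\sqrt E$.
\end{lemma}

\begin{proof}
Since $|K_\rho|\ge|B_\rho|/4$, the last inequality follows from the previous one. By scaling let $r=1$. The number $\theta$ is fixed in Step 3. Suppose that the claim fails for a sequence $K^k,v_k,\eta_k,F_k$ with $d(F_k)\to0$ and $\gamma_k^2:=E_k\to0$. Necessarily $\gamma_k>0$.

Discard the bounding planes that miss $B_1$. By \eqref{W1} we may apply rigid motions in the domain and in the target. Along a subsequence we may thus assume that the wedge $K$ is fixed, that the balls have centers $z_k\to z\in\overline K$, and that $F_k\to I$. Put $D_\rho:=K\cap B_\rho(z)$.

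\textbf{Step 1 (linearization).} Let $w_k:=(v_k-F_kx-a_k)/\gamma_k$, where $a_k$ makes the mean on $D_{3/4}$ vanish. Along a subsequence $w_k\rightharpoonup w$ in $H^1(D_{3/4})$, and $\int_{D_{3/4}}|\nabla w|^2\le|B_1|$. The functions
\[
g_k(G):=\gamma_k^{-2}\big(V(F_k+\gamma_kG)-W(F_k)-\gamma_kDW(F_k):G\big)
\]
are quasiconvex and satisfy $|g_k(G)|\le C|G|^2$, hence \eqref{lip}. They converge locally uniformly to $q(G):=\frac12\CC G:G$.

If $G_k\rightharpoonup G$ in $L^2(D_\rho)$ and $H\in L^\infty(D_\rho)$, then
\begin{equation}\label{shift}
\int_{D_\rho}\big(g_k(G_k+H)-g_k(G_k)\big)\to\int_{D_\rho}\big(q(G+H)-q(G)\big).
\end{equation}
Indeed, this is true with $q$ in place of $g_k$, since the integrand is then affine in $G_k$. The difference of the two integrands tends to zero uniformly on $\{|G_k|\le M\}$. By \eqref{lip}, its integral over $\{|G_k|>M\}$ is $O(1/M)$.

Let $(\varphi_k)$ be bounded in $H^1(D_{3/4})$ and vanish near $\partial B_{3/4}(z)$. Since $F_k$ is free, $\int DW(F_k):\nabla\varphi_k=0$. Since $\eta_k/\gamma_k^2\le\sqrt{\eta_k}\to0$, we get
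\begin{equation}\label{almost}
\int_{D_{3/4}}g_k(\nabla w_k)\le\int_{D_{3/4}}g_k(\nabla w_k+\nabla\varphi_k)+o(1).
\end{equation}
Take $\varphi_k=t\psi$ with $\psi$ smooth, use \eqref{shift}, and let $t\to0^\pm$. This shows that $w$ satisfies the hypothesis of Lemma \ref{linear}. In particular $\nabla w$ is bounded on $D_{1/2}$.

\textbf{Step 2 (strong convergence).} Let $\frac14\le s<t\le\frac12$, and let $\zeta\in C_c^\infty(B_t(z),[0,1])$ equal $1$ on $B_s(z)$. Put
\[
\varphi_k:=\zeta(w_k-w),\qquad b_k:=\int_{D_t\setminus D_s}\big(|\nabla w_k|^2+|\nabla w|^2\big).
\]
We use in turn \eqref{coercive}, the convergence $w_k\to w$ in $L^2$, \eqref{shift} with $H=-\nabla w$, and \eqref{almost} with $-\varphi_k$:
\begin{align*}
c\int_{D_{1/4}}|\nabla w_k-\nabla w|^2&\le\int_{D_t}g_k(\nabla\varphi_k)\le\int_{D_s}g_k(\nabla w_k-\nabla w)+Cb_k+o(1)\\
&=\int_{D_s}\big(g_k(\nabla w_k)-g_k(\nabla w)\big)+Cb_k+o(1)\le C'b_k+o(1).
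\end{align*}
The constant $C'$ does not depend on $s,t$. Averaging over $M$ disjoint annuli bounds the upper limit of the left side by $C/M$. Hence $\nabla w_k\to\nabla w$ in $L^2(D_{1/4})$.

\textbf{Step 3 (conclusion).} Let $G:=\nabla w(z)$. Along a subsequence, the same bounding planes meet $B_\theta(z_k)$ for all $k$. Let $m$ be the normal of one of them. The projection of $z$ on that plane lies on the closed face, at distance at most $\theta$ from $z$. So $|(\CC G)m|\le C\theta^{1/4}$ by Lemma \ref{linear}. As $DW(F_k)m=0$, we get
\[
|DW(F_k+\gamma_kG)m|\le\gamma_k\big(C\theta^{1/4}+o(1)\big).
\]
Lemma \ref{projection} provides $F_k'$, free in $B_\theta(z_k)$, with $|F_k'-F_k-\gamma_kG|\le\gamma_k(C\theta^{1/4}+o(1))$. By Step 2 and Lemma \ref{linear},
\[
\limsup_{k\to\infty}\gamma_k^{-2}\fint_{K\cap B_\theta(z_k)}|\nabla v_k-F_k'|^2\le C_*\theta^{1/2},
\]
where $C_*$ depends only on $W$. Choosing $\theta$ with $C_*\theta^{1/2}<\frac18$ gives a contradiction.
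\end{proof}

Now let $\A$ be isolated with radius $\delta$. Let $\G_h^V$ be $\G_h$ with $V$ in place of $W$, and consider
\begin{equation}\label{problemV}
\min\big\{\G_h^V(y):\ y\in H^1(S^h,\R^3),\ \dist(\bar y,\A)\le\delta\big\}.
\end{equation}

\begin{lemma}\label{convergence}
For small $h$ problem \eqref{problemV} has a solution. Any solutions $y_h$ satisfy
\[
h^{-3}\G_h^V(y_h)\to\F_0(\A),\qquad\dist(\bar y_h,\A)\to0,\qquad\int_{S^h}V(\nabla y_h)\le Ch^3,
\]
and all their limits in the sense of Theorem \ref{FJMM} belong to $\A$. Moreover, whenever $\rho_h\to0$,
\begin{equation}\label{noconcentration}
\sup_{x\in\overline{S^h}}\ h^{-3}\int_{S^h\cap B_{\rho_h}(x)}V(\nabla y_h)\to0.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1 (upper bound and existence).} Let $u\in\A$, let $b\in C^\infty(\overline S,\R^3)$, and put $z_h(x+tn):=u+tn_u+\frac12t^2b$. Then $\bar z_h\to u$, so $z_h$ is admissible for small $h$. Also
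\[
R_u^T\nabla z_h=I+tG+O\big(t^2(1+|\Pi_u|)\big),\qquad G:=\Pi_u-\Pi+R_u^Tb\otimes n.
\]
Since $V\le Cd^2$, dominated convergence gives $h^{-3}\int V(\nabla z_h)\to\frac1{24}\int_S\CC G:G$. By pointwise minimization and density, the infimum of this limit over $b$ is $\B(u)$. So the infimum in \eqref{problemV} is at most $h^3(\F_0(\A)+o(1))$.

Up to translations $\I$ is bounded in $L^2$, so $\int_Sf\cdot\bar y$ is bounded on the admissible set. This set is weakly sequentially closed in $H^1$. The functional $\G_h^V$ is coercive up to translations, and it is weakly lower semicontinuous because $V\ge0$ is quasiconvex with quadratic growth \cite[Chapter 8]{D}. Hence a solution exists, and $\int V(\nabla y_h)\le Ch^3$.

\textbf{Step 2 (convergence).} Given a vanishing sequence of thicknesses, let $u$ be a subsequential limit from Theorem \ref{FJMM}. Then $\dist(u,\A)\le\delta$, and $\F_0(u)\le\F_0(\A)$ by Step 1. Thus $u\in\A$. This proves the first two limits, and along the subsequence
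\begin{equation}\label{total}
h^{-3}\int_{S^h}V(\nabla y_h)\to\B(u).
\end{equation}

\textbf{Step 3 (no concentration).} Suppose that \eqref{noconcentration} fails along a sequence of centers $x_h$. We may assume that $x_h\to p\in\overline S$ and that \eqref{total} holds. Apply Theorem \ref{FJMM} to the surface $S\setminus\overline{B_r(p)}$, with $r$ small, and subtract the result from \eqref{total}. This gives
\[
\limsup_{h\to0}h^{-3}\int_{S^h\cap B_{\rho_h}(x_h)}V(\nabla y_h)\le C\int_{S\cap B_r(p)}|\Pi_u-\Pi|^2.
\]
The right side vanishes as $r\to0$, a contradiction.
\end{proof}

We next flatten the shell. Extend $\overline S$ to a larger smooth surface, with signed distance $t$ and projection $\pi$. Write $S=\{\varrho<0\}$, where $\varrho$ is smooth and $\nabla\varrho\ne0$ on $\partial S$, and put $b:=\varrho\circ\pi$. Near $\overline S$ we have $S^h=\{|t|<h/2,\ b<0\}$ and $\nabla t\cdot\nabla b=0$.

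Let $x_0\in\overline{S^h}$ lie in a fixed small neighborhood of $\partial S$. Take an orthonormal basis with $m_1=\nabla b(x_0)/|\nabla b(x_0)|$ and $m_3=\nabla t(x_0)$, and let $\Phi$ be the local inverse of
\[
x\mapsto\frac{b(x)-b(x_0)}{|\nabla b(x_0)|}\,m_1+\big((x-x_0)\cdot m_2\big)m_2+\big(t(x)-t(x_0)\big)m_3.
\]
For the other points $x_0\in\overline{S^h}$, take any unit vector $m_1\perp m_3$ and use $(x-x_0)\cdot m_1$ as first coordinate. In both cases, with $r_*>0$ and $C$ independent of $h$ and $x_0$,
\begin{equation}\label{chart}
\Phi(0)=x_0,\qquad|\nabla\Phi(\xi)-I|\le C|\xi|\ \text{ on }B_{r_*},\qquad\Phi^{-1}(S^h)\cap B_{r_*}=P\cap B_{r_*}.
\end{equation}
Here $P$ is a slab of thickness $h$, possibly cut by an orthogonal plane. Inside $B_{h/2}$ it coincides with a wedge $K$ such that $0\in\overline K$.

\begin{lemma}\label{regularity}
There are $\alpha>0$ and $\eps_h\to0$ such that, for small $h$, every solution $y_h$ of \eqref{problemV} belongs to $C^{1,\alpha}(\overline{S^h},\R^3)$ and satisfies
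\[
d(\nabla y_h)\le\eps_h,\qquad|\nabla y_h(x)-\nabla y_h(x')|\le\eps_h\big(|x-x'|/h\big)^\alpha\quad\text{if }|x-x'|\le h/8.
\]
\end{lemma}

\begin{proof}
Fix $x_0\in\overline{S^h}$ and set $v:=y_h\circ\Phi$.

\textbf{Step 1.} We show that $v$ is a $\kappa r$-minimizer on $K_r$ for all $r\le h/2$, with $\kappa$ independent of $h$ and $x_0$. Let $\varphi\in H^1(K_r,\R^3)$ vanish near $\partial B_r$. Put $U:=\Phi(K_r)$ and $\psi:=\varphi\circ\Phi^{-1}$, extended by zero to $S^h$. Integrating along a direction parallel to the faces of $K$ gives $\int|\psi|^2\le Cr^2\int|\nabla\psi|^2$. Hence $\|\bar\psi\|^2_{L^2(S)}\le Ch\int|\nabla\psi|^2$.

If $\int|\nabla\psi|^2\le1$, then $y_h+\psi$ is admissible for small $h$, because $\dist(\bar y_h,\A)\to0$. Minimality yields
\begin{equation}\label{local}
\int_UV(\nabla y_h)\le\int_UV(\nabla y_h+\nabla\psi)+Ch^2\int_U|\psi|.
\end{equation}
If $\int|\nabla\psi|^2>1$, then \eqref{local} holds as well, since its left side is at most $Ch^3$ and its right side is at least $c-Ch^3$. The last term in \eqref{local} is at most $Cr\int_U(1+|\nabla\psi|^2)$. By \eqref{lip} and \eqref{chart},
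\[
\big|V\big(G(\nabla\Phi)^{-1}\big)\det\nabla\Phi-V(G)\big|\le Cr(1+|G|^2)\quad\text{on }B_r.
\]
A change of variables in \eqref{local} proves the assertion.

\textbf{Step 2.} Put $r_i:=\theta^ih/2$. The sets $r_0^{-1}K_{r_0}$ are convex, lie in $B_1$ and contain a ball of radius $\frac14$. So \eqref{rigidity} holds on them with a uniform constant, and there is $F_0\in SO(3)$ with
\[
E_0:=\fint_{K_{r_0}}|\nabla v-F_0|^2+\sqrt{\kappa r_0}\le Ch^{-3}\int_{S^h\cap B_h(x_0)}V(\nabla y_h)+C\sqrt h.
\]
By \eqref{noconcentration}, the supremum $\omega_h^2$ of the right side over $x_0$ and over all solutions tends to zero.

The matrix $F_0$ is free, because $DW(F_0)=0$. Lemma \ref{decay} and $\sqrt\theta\le\frac18$ give inductively matrices $F_i$, free in $B_{r_i}$, with
\[
\fint_{K_{r_i}}|\nabla v-F_i|^2+\sqrt{\kappa r_i}\le4^{-i}\omega_h^2,\qquad|F_{i+1}-F_i|\le C2^{-i}\omega_h.
\]
The induction continues because $d(F_i)\le C\omega_h\le\eps_1$ for small $h$.

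Let $F(x_0):=\lim F_i$, and define $\alpha\in(0,1)$ by $\theta^\alpha=\frac12$. Returning to $y_h$ by \eqref{chart}, we obtain
\[
d(F(x_0))\le C\omega_h,\qquad\fint_{S^h\cap B_r(x_0)}|\nabla y_h-F(x_0)|^2\le C\omega_h^2(r/h)^{2\alpha}\quad\text{for }r\le h/4.
\]
Hence $\nabla y_h=F$ a.e. If $r=|x-x'|\le h/8$, compare the estimates on $B_r(x)\subset B_{2r}(x')$, using $|S^h\cap B_r(x)|\ge cr^3$. This gives $|F(x)-F(x')|\le C\omega_h(r/h)^\alpha$.
\end{proof}

By Lemma \ref{regularity} the maps $y_h$ are uniformly Lipschitz. So the convergence in Theorem \ref{FJMM} implies, along the same subsequence,
\begin{equation}\label{uniform}
\sup_{S^h}|y_h-u\circ\pi|\to0.
\end{equation}

\begin{lemma}\label{injective}
If every $u\in\A$ is injective on $\overline S$, then for small $h$ every solution of \eqref{problemV} is injective on $\overline{S^h}$.
\end{lemma}

\begin{proof}
Suppose that $y_h(x_h)=y_h(x_h')$ with $x_h\ne x_h'$, along a sequence $h\to0$. We may assume \eqref{uniform}. Since $u$ is injective on the compact set $\overline S$, we get $|x_h-x_h'|\to0$. Use the chart \eqref{chart} at $x_h$, and write $x_h'=\Phi(\xi)$, $\rho:=|\xi|$ and $v:=y_h\circ\Phi$. Then $v(\xi)=v(0)$ and $\rho\to0$.

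If $\rho\le h/16$, Lemma \ref{regularity} shows that $\nabla v$ is within $o(1)$ of a single rotation on the segment $[0,\xi]\subset\overline P$. This contradicts $v(\xi)=v(0)$.

Let $\rho>h/16$ and $M:=\lceil\rho/h\rceil$, so that $Mh\le17\rho$. The points $0$ and $\xi$ lie in a box $T\subset\overline P$ made of $M\times M\times1$ cubes $Q$ of side $h$. Apply \eqref{rigidity} on each $\Phi(Q)$, obtaining rotations $R_Q$, and on each $\Phi(Q\cup Q')$ with $Q,Q'$ adjacent. This gives
\[
\sum_Q\int_{\Phi(Q)}|\nabla y_h-R_Q|^2+h^3\sum_{Q\sim Q'}|R_Q-R_{Q'}|^2\le C\int_{\Phi(T)}V(\nabla y_h).
\]
Let $\bar R$ be the mean of the $R_Q$. The discrete Poincar\'e inequality reads $\sum_Q|R_Q-\bar R|^2\le CM^2\sum_{Q\sim Q'}|R_Q-R_{Q'}|^2$. Since $|T|=M^2h^3$, \eqref{noconcentration} yields
\[
\fint_T|\nabla v-\bar R|^2\le Ch^{-3}\int_{\Phi(T)}V(\nabla y_h)+C\rho^2\to0.
\]
In particular $d(\bar R)\to0$.

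Map $T$ affinely onto the unit cube. The function $\zeta\mapsto(v(\zeta)-\bar R\zeta)/\rho$ becomes a function whose gradient is bounded and tends to zero in $L^2$, hence in $L^4$. By Morrey's inequality its oscillation tends to zero. Thus $|\bar R\xi|=o(\rho)$, which contradicts $d(\bar R)\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{general}]
Let $h$ be small and let $y_h$ solve \eqref{problemV}. By Lemma \ref{regularity}, $V(\nabla y_h)=W(\nabla y_h)$. Since $V\le W$, the map $y_h$ solves \eqref{problem}, and the two minimal values agree. It follows that every solution of \eqref{problem} solves \eqref{problemV}, so the previous lemmas apply to it.

Lemma \ref{regularity} gives (a) in Definition \ref{stable}. Since $\dist(\bar y_h,\A)<\delta$, the constraint is inactive, which gives (c). For $\psi\in C^1(\R^3,\R^3)$ we may differentiate $\G_h(y_h+s\psi)$ at $s=0$, because $\nabla y_h$ takes values in a compact subset of $\mathcal U$. We obtain
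\[
\int_{S^h}DW(\nabla y_h):\nabla\psi=\int_{S^h}f_h\cdot\psi.
\]
The stress is continuous on $\overline{S^h}$ and $f_h$ is bounded, so (b) follows. For small $h$ the tensor $D^2W(\nabla y_h)$ is H\"older continuous and satisfies the strict Legendre--Hadamard condition. If $f=0$, difference quotients and interior Schauder estimates \cite{G} give $y_h\in C^2(S^h,\R^3)$. This proves (i).

Statement (ii) follows from Lemmas \ref{convergence} and \ref{regularity} and from \eqref{uniform}, except for the convergence of gradients. The tangential derivatives converge by Theorem \ref{FJMM}. Since $d(\nabla y_h)\to0$ uniformly, the normal derivative is, up to $o(1)$, the cross product of the derivatives along an oriented orthonormal tangent frame. So it converges to $n_u$. Statement (iii) is Lemma \ref{injective}.
\end{proof}

It remains to find isolated sets. In the next two lemmas $f=0$. Let $U_1,\dots,U_N$ be nonempty connected open subsets of $S$ on which the Gauss curvature is positive. If $u\in\I$, then by Theorem \ref{HV} the tensor $\Pi_u$ is continuous on $U_i$ and has positive determinant. So it is definite, with constant sign on $U_i$. We define the \emph{signature} $\sigma(u)\in\{\pm1\}^N$ by letting $\sigma_i(u)$ be the sign of $\tr\Pi_u\,\tr\Pi$ on $U_i$.

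\begin{lemma}\label{signature}
If $\I_\sigma:=\{u\in\I:\sigma(u)=\sigma\}$ is nonempty, then the set $\A_\sigma$ of minimizers of $\B$ on $\I_\sigma$ is isolated, with some radius.
\end{lemma}

\begin{proof}
The inequalities $\sigma_i\tr\Pi_u\,\tr\Pi\ge0$ on $U_i$ are preserved by the convergence in (I1). Hence each $\I_\sigma$ is closed under this convergence, and $\A_\sigma\ne\emptyset$.

If no radius works, there are $u_j\in\I\setminus\A_\sigma$ and $v_j\in\A_\sigma$ with $\|u_j-v_j\|_{L^2}\to0$ and $\B(u_j)\le\B(v_j)$. Then $\sigma(u_j)\ne\sigma$, and we may assume that $\sigma(u_j)$ is constant. By (I1), up to translations the two sequences have a common subsequential limit. This limit has two different signatures, a contradiction.
\end{proof}

A cylinder has no points of positive curvature. In this case we use the fact that its cross sections are closed curves.

\begin{lemma}\label{tube}
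Let $S=\mathbb S^1\times(0,L)$. The set $\A_*$ of compositions of $u_*$ with rigid motions is isolated, with some radius, and $\B(u_*)=2\mathsf D|S|$.
\end{lemma}

\begin{proof}
Use the coordinates $(s,z)\mapsto(\cos s,\sin s,z)$ and the outer normal, so that $\Pi=e_1\otimes e_1$. For $u\in\I$ put
\[
T:=\partial_su,\quad Z:=\partial_zu,\quad A:=-\Pi_u,\quad H:=A-e_1\otimes e_1.
\]
Then $n_u=T\times Z$ and $\partial_\alpha\partial_\beta u=A_{\alpha\beta}n_u$. By (I2), $H=0$ if and only if $u\in\A_*$.

\textbf{Step 1.} For a symmetric $2\times2$ matrix $M$ we have $(1-\nu)|M|^2+\nu(\tr M)^2=|M|^2+2\nu\det M$. Take $M=H+2e_1\otimes e_1$ and use $0=\det A=\det H+H_{22}$. The integrand of $\B$ becomes $4+4H_{11}+|H|^2-2\nu\det H$. Hence $\B(u_*)=2\mathsf D|S|$, and
\begin{equation}\label{expansion}
\frac2{\mathsf D}\big(\B(u)-\B(u_*)\big)\ge(1-|\nu|)\|H\|_{L^2}^2+4\int_SH_{11}.
\end{equation}

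\textbf{Step 2.} We claim that, if $\|H\|_{L^2}$ is small,
\begin{equation}\label{cubic}
\int_SH_{11}\ge-C\|H\|_{L^2}^3.
\end{equation}
Since $T,n_u\in H^1$, in the sense of distributions
\[
\partial_zA_{11}-\partial_sA_{12}=\partial_z(n_u\cdot\partial_sT)-\partial_s(n_u\cdot\partial_zT)=\partial_zn_u\cdot\partial_sT-\partial_sn_u\cdot\partial_zT=0.
\]
The last equality holds because the derivatives of $T$ are parallel to $n_u$. So $\int_0^{2\pi}A_{11}\,ds$ has the same value for a.e.\ $z$. By Fubini's theorem we can choose such a $z$ with
\[
\beta^2:=\int_0^{2\pi}|H(s,z)|^2\,ds\le\|H\|^2_{L^2}/L,
\]
and for which $T,Z\in H^1(\mathbb S^1)$, $\int T\,ds=0$, $T'=kn_u$ and $Z'=H_{12}n_u$. Here $k:=A_{11}(\cdot,z)$.

Let $e:=Z(0)$, $p:=e\cdot T$ and $q:=e\cdot n_u$. Since $|Z-e|\le C\beta$, we have $|p|+|q|\le C\beta$ and $e\cdot Z=\sqrt{1-p^2-q^2}$. The projection $T-pe$ is a closed curve in $e^\perp\setminus\{0\}$. With a suitable orientation, its angular velocity is
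\[
-\frac{e\cdot(T\times T')}{1-p^2}=k\,\frac{\sqrt{1-p^2-q^2}}{1-p^2}=k\Big(1+\frac{p^2-q^2}2+O(\beta^4)\Big).
\]
The integral of this function lies in $2\pi\mathbb Z$ and equals $2\pi+O(\beta)$, so it is $2\pi$. Using $p'=kq$ and $\|k-1\|_{L^2}\le\beta$, we find
\[
\int_0^{2\pi}(k-1)=\frac12\int_0^{2\pi}k(q^2-p^2)+O(\beta^4)=\frac12\int_0^{2\pi}\big((p')^2-p^2\big)+O(\beta^3).
\]
Since $\int p=0$, the last integral is nonnegative by Wirtinger's inequality. As $\int_SH_{11}=L\int_0^{2\pi}(k-1)$, this proves \eqref{cubic}.

\textbf{Step 3.} If $\A_*$ is not isolated, there are $u_j\in\I\setminus\A_*$ with $\B(u_j)\le\B(u_*)$ and, after rigid motions, $u_j\to u_*$ in $L^2$. By (I1) the corresponding fields $H_j$ tend to zero weakly in $L^2$. By \eqref{expansion} they tend to zero strongly. Then \eqref{expansion} and \eqref{cubic} give
\[
(1-|\nu|)\|H_j\|_{L^2}^2\le C\|H_j\|_{L^2}^3.
\]
So $H_j=0$ for large $j$, a contradiction.
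\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{eversion}]
Let $S$ be a domain of the unit sphere with the outer normal, so that $\Pi$ is the identity. Apply Lemma \ref{signature} with $N=1$, $U_1=S$ and $\sigma=-1$. The class $\I_\sigma$ contains $u_*$. For $u\in\I_\sigma$ the tensor $A:=-\Pi_u$ is positive definite with $\det A=1$. So $a:=\tr A\ge2$, with equality only if $A=I$. The integrand of $\B$ is
\[
(a+2)^2-2(1-\nu)\det(A+I)=(a+2)(a+2\nu)\ge8(1+\nu),
\]
with equality only if $a=2$. By (I2), $\A_\sigma$ consists of the compositions of $u_*$ with rigid motions, and $\B(u_*)=4\mathsf D(1+\nu)|S|$.

For the cylinder, the same set is isolated by Lemma \ref{tube}. In both cases its elements are injective on $\overline S$, so all parts of Theorem \ref{general} apply. By part (ii), composing $y_h$ with suitable rigid motions gives \eqref{insideout}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{elliptic}]
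Let $U_1$ be a small disc on which the Gauss curvature is positive, and let $\sigma=-1$. Since $u_*\in\I_\sigma$, Lemma \ref{signature} applies. For $u\in\A_\sigma$ we have $\Pi_u\ne\Pi$ on $U_1$, so $\B(u)>0$. We conclude by Theorem \ref{general}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{global}]
By (I1), the set $\A$ of global minimizers of $\F_0$ is nonempty. It is isolated with any radius. Let $h^{-3}\G_h(y)\le\F_0(\A)+1$ and $\int_S\bar y=0$, and put $E:=h^{-3}\int W(\nabla y)$. Poincar\'e's inequality on $S$ gives
\[
\|\bar y\|^2_{L^2}\le Ch^{-1}\int_{S^h}|\nabla y|^2\le C(1+h^2E).
\]
Hence $E\le C(1+h\sqrt E)$. So $E\le C$, and $\dist(\bar y,\A)\le\delta$ for some $\delta$ independent of $h$. With this $\delta$ and small $h$, the solutions of \eqref{problem} are exactly the global minimizers of $\G_h$, and Theorem \ref{general} applies.
\end{proof}

\section{Arbitrarily many stable states of an unloaded body: an example}\label{example}

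We apply the results to a sheet with $N$ dimples, each of which can be pushed through on its own. Let $f=0$ and let $D\subset\R^2$ be the unit disc. Choose $g_1,\dots,g_N\in C_c^\infty(D)$ with disjoint supports, each having a nondegenerate maximum. Let $S_\eps$ be the graph of $\eps\sum_ig_i$ over $D$. Let $U_i\subset S_\eps$ lie over a small disc on which $\det\nabla^2g_i>0$. We regard maps on $S_\eps$ as maps on $D$.

\begin{lemma}\label{dimples}
For small $\eps>0$ and every $\sigma\in\{\pm1\}^N$, the set $\A_\sigma$ is nonempty and its elements are injective on $\overline D$.
\end{lemma}

\begin{proof}
The map $u_\sigma(x):=(x,\eps\sum_i\sigma_ig_i(x))$ induces the metric $I+\eps^2\sum_i\nabla g_i\otimes\nabla g_i$, which does not depend on $\sigma$. So $u_\sigma\in\I_\sigma$, and $\B(u_\sigma)\le C\eps^2$. Hence $\A_\sigma\neq\emptyset$ by Lemma \ref{signature}, and every $u\in\A_\sigma$ satisfies $\|\Pi_u\|_{L^2}\le C\eps$. The Christoffel symbols are $O(\eps^2)$, so $\|\nabla^2u\|_{L^2(D)}\le C\eps$.

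We conclude by a known argument; compare \cite{MS} and \cite[Section 2.2]{HV}. Let $x\ne x'$ in $\overline D$ and $\rho:=|x-x'|$. The convex set $O:=D\cap B_{2\rho}(x)$ contains a disc of radius $c\rho$. If $F$ is the mean of $\nabla u$ on $O$, Poincar\'e's inequality gives $\fint_O|\nabla u-F|^2\le C\eps^2$. Since $|\nabla u\,\xi|\ge|\xi|$ a.e., we have $|F\xi|\ge(1-C\eps)|\xi|$. Since $\nabla u$ is bounded, Morrey's inequality with exponent $4$ gives
\[
|u(x')-u(x)-F(x'-x)|\le C\sqrt\eps\,\rho.
\]
Thus $|u(x')-u(x)|\ge(1-C\sqrt\eps)\rho>0$.
\end{proof}

Fix such an $\eps$. The sets $\A_\sigma$ are disjoint, invariant under rigid motions, and compact up to translations. They are therefore at positive distance from each other. Applying Theorem \ref{general} to each of them, we obtain the following.

\begin{corollary}
For every $W$ satisfying \eqref{W1}--\eqref{W3} and every $N$, there is a Lipschitz domain homeomorphic to a ball on which \eqref{free} has at least $2^N$ injective stable equilibria, no two of which differ by a rigid motion.
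\end{corollary}

\end{document}
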